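\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\PW{{\mathcal P}}
\def\Ok{{\mathcal O}}
\def\E{{\mathcal E}}
\def\D{{\mathcal D}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\bb{{\mathfrak b}}
\def\w{\wedge}
\def\dbar{\bar\partial}
\def\loc{{\rm loc}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[Spectral synthesis for exponential polynomials]
{Spectral synthesis and global Brian\c con-Skoda theorems for exponential polynomials}
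\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\phi$ and $f=(f_1,\ldots,f_m)$ be entire in $\C^n$. By the theorem of Brian\c con and Skoda, \cite{BS}, local boundedness of $|\phi|/|f|^{\min(m,n)}$ forces every germ of $\phi$ into the ideal generated by the $f_j$. Andersson, \cite{A}, used residue calculus to find similar size conditions for product ideals and determinant ideals, and the local theory has since been carried to very general rings, \cite{MMRS}. Explicit division methods were developed largely for the sake of a global problem, see \cite{BGVY}: to pass from local membership to division with control of the growth at infinity. This paper concerns that problem for exponential polynomials.

Let $\PW$ be the Paley-Wiener algebra, i.e., the algebra of Fourier transforms of compactly supported distributions in $\R^n$, with its usual topology. Given a submodule $I\subset\PW^r$, let $I_\loc$ consist of all $\phi\in\PW^r$ whose germ at $a$ lies in $I\Ok_a$ for every $a\in\C^n$. Then
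$$
I\subset\bar I\subset I_\loc,
$$
where the bar denotes topological closure. The equality $\bar I=I_\loc$ is the dual form of {\it spectral synthesis}. It says that the exponential solutions span a dense subspace of the solutions of the corresponding system of convolution equations. It holds for ideals in one variable by Schwartz, \cite{S}, for principal ideals by Malgrange, \cite{M}, and for modules generated by polynomials by the fundamental principle, \cite{E}, \cite{P}. Gurevich, \cite{G2}, showed that it fails in general when $n\ge 2$.

After this counterexample attention turned to {\it exponential polynomials}, i.e., finite sums
$$
f(z)=\sum_\gamma P_\gamma(z)e^{i\gamma\cdot z},\qquad \gamma\in\R^n,\quad P_\gamma\in\C[z].
$$
They are the symbols of the difference-differential operators
$$
f(D)u(x)=\sum_\gamma P_\gamma(D)u(x+\gamma),\qquad D=-i\partial/\partial x.
$$
The case of two variables was studied in \cite{G1} and \cite{BTY}. Berenstein and Taylor, \cite{BT}, treated slowly decreasing complete intersections. Berenstein and Yger, \cite{BY1}, \cite{BY2}, made a systematic study of the problem and obtained positive results, among them inclusions of Brian\c con-Skoda type, under restrictions on the frequencies, the coefficients, or the zero set. As far as we know the general problem has remained open for $n\ge3$, even for finitely many generators without common zeros. Our main result solves it.

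\begin{thm}\label{main}
Let $I\subset\PW^r$ be generated by an arbitrary family of $r$-tuples of exponential polynomials. For each $\phi\in I_\loc$ the ideal $\{g\in\PW;\ g\phi\in I\}$ is dense in $\PW$. In particular, $\bar I=I_\loc$.
\end{thm}

The dual statement reads as follows.

\begin{thm}\label{synth}
Consider a finite or infinite system of linear difference-differential equations with constant coefficients,
$$
\sum_{k=1}^r f_{jk}(D)u_k=0,\qquad j\in J.
$$
Every smooth solution is a limit in $C^\infty(\R^n)^r$ of finite sums of solutions of the form $P(x)e^{ia\cdot x}$, where $a\in\C^n$ and $P\in\C[x]^r$.
\end{thm}

By regularization the same holds for continuous solutions and for distribution solutions, in the respective topologies.

Theorem~\ref{main} turns every local membership criterion into a global one. We record two instances; the theorems on products of ideals in \cite{A} carry over in the same way.

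\begin{thm}\label{bs}
Let $\phi\in\PW$.

\noindent (i) If $f$ is an $m$-tuple of exponential polynomials and locally $|\phi|\le C|f|^{\min(m,n)+r-1}$, then $\phi$ is in the closure of the ideal $(f)^r$ in $\PW$.

\noindent (ii) If $G$ is the tuple of maximal minors of an $r\times m$ matrix of exponential polynomials, $r\le m$, and locally $|\phi|\le C|G|^{\min(n,m-r+1)}$, then $\phi$ is in the closure of $(G)$ in $\PW$.
\end{thm}

Nothing is assumed about the growth of the local constants $C$, so this does not follow from the $L^2$-estimates behind \cite{BS}.

\begin{ex}\label{liou}
The closures cannot be omitted. Let $I=(\sin\pi z,\sin\pi\alpha z)$ with $\alpha$ real and irrational. Then $z\in I_\loc$. If $z\in I$, then $|\sin\pi\alpha k|\ge k^{-C}$ for all integers $k\ge2$, and this fails when $\alpha$ is a Liouville number.
\end{ex}

For inhomogeneous systems a larger ring is needed. For instance, the equations $u'=v_1$ and $u(x+1)-u(x)=v_2$ imply that $v_2(x)=\int_x^{x+1}v_1$. By a {\it linear form} we mean a function $\xi\cdot z-c$ with $\xi\in\R^n\setminus\{0\}$ and $c\in\C$. Let $Q$ be the multiplicative set generated by the linear forms and the nonzero constants. Let $A$ be the ring of exponential polynomials, and let $H$ be the ring of all entire functions $f/q$ with $f\in A$ and $q\in Q$. Then $A\subset H\subset\PW$.

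\begin{thm}\label{inhom}
Let $F$ be an $s\times r$ matrix of exponential polynomials. Then $v\in C^\infty(\R^n)^s$ is in the closure of $F(D)C^\infty(\R^n)^r$ if and only if $b(D)\cdot v=0$ for all rows $b\in H^s$ such that $bF=0$.
\end{thm}

The small divisors in Example~\ref{liou} are exceptional. Let $\Gamma\subset\R^n$ be a finitely generated group that spans $\R^n$, and let $A_\Gamma$ be the ring of exponential polynomials with frequencies in $\Gamma$. For $c\in\Hom(\Gamma,\C^*)\simeq(\C^*)^N$ put $f^c=\sum c(\gamma)P_\gamma e^{i\gamma\cdot z}$. Thus each of $N$ basic shift operators is multiplied by a constant.

\begin{thm}\label{generic}
Let $F$ be an $s\times r$ matrix over $A_\Gamma$. For almost every $c$ the following holds. The module $I\subset\PW^r$ generated by the rows of $F^c$ is equal to $I_\loc$. Moreover, for smooth $v$ the system $F^c(D)u=v$ has a smooth solution if and only if $b(D)\cdot v=0$ for all $b\in A_\Gamma^s$ such that $bF^c=0$.
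\end{thm}

In particular, after almost every such twist of the generators, Theorem~\ref{bs} holds without closures.

\begin{remark}
We prove Theorems~\ref{main} to \ref{inhom} for generators in $H$. This ring contains the Fourier transforms of the characteristic functions of polytopes. Hence a continuous function is determined by its integrals over all translates of a given family of polytopes if and only if these Fourier transforms have no common zero in $\C^n$.
\end{remark}

\begin{remark}\label{cplx}
All five theorems also hold for complex frequencies. Then $\PW$ is the algebra of entire functions of exponential type, $C^\infty(\R^n)$ is replaced by $\Ok(\C^n)$, and $\xi$ may be complex. We treat both cases at once.
\end{remark}

\begin{remark}
We make no claim about the arithmetic question, going back to Ehrenpreis, whether $I$ is closed when it is finitely generated and all coefficients and frequencies are algebraic.
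\end{remark}

The proof avoids lower bounds for exponential polynomials. Instead we show that $\PW$ is flat over $H$ up to modules whose elements have dense annihilators. In Section~\ref{div} we divide in $\PW$ at the cost of a power of a Jacobian. In Section~\ref{prim} we use Ax's theorem, \cite{Ax}, to see that where this is not enough, the zero set lies in hyperplanes defined by linear forms. The ring $H$ restricts to the corresponding ring on such a hyperplane, and in Section~\ref{flat} this leads to an induction over $n$. Section~\ref{dual} contains the applications.

Several ingredients are borrowed. The Koszul complex method with bounds is due to H\"ormander, \cite{H2}, and we use it in the formalism of \cite{A}. Jacobian estimates near the zero set are a standard device in interpolation, cf.\ \cite{BT}. Entire quotients of exponential polynomials were studied in \cite{BD}, and the one-variable version of $H$ is used in the theory of delay systems, \cite{GL}. Conditions on transcendence degrees like those in Section~\ref{prim}, and their analysis by differential forms, are familiar from the work of Zilber, \cite{Z}, and Kirby, \cite{K}.

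\section{Division with the Jacobian as denominator}\label{div}

Let $\F$ be $\R$ or $\C$, according to the two cases in Remark~\ref{cplx}, and put
$$
p(z)=(1+|\im z|^2)^{1/2}+\log(1+|z|^2)\quad\text{or}\quad p(z)=(1+|z|^2)^{1/2},
$$
respectively. The function $p\ge1$ is smooth and plurisubharmonic, it has bounded gradient, and $1+|z|^2\le e^{2p}$. The algebra $\PW=\PW_n$ consists of the entire functions such that $|\phi|\le e^{Cp}$ for some $C$. It is the inductive limit of the Banach spaces with norms $\sup|\phi|e^{-Cp}$. By Cauchy's estimates $\PW$ is closed under differentiation, and the $L^2$-norms with weights $e^{-Cp}$ give the same space and topology. Multiplication by a fixed element is continuous, and so is the inclusion $\PW_k\to\PW_n$ for $k\le n$. The objects $\PW$, $A$, $Q$, and $H$ are invariant under $GL_n(\F)$ and under complex translations.

We use two standard facts. If $\varphi$ is plurisubharmonic and $\beta$ is a $\dbar$-closed $(0,s)$-form, $s\ge1$, then $\dbar\eta=\beta$ has a solution with
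\begin{equation}\label{horm}
\int|\eta|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int|\beta|^2e^{-\varphi},
\end{equation}
provided that the right hand side is finite, \cite[Theorem~4.4.2]{H3}. Moreover, an equation $\dbar\eta=\beta$ between $L^2_\loc$-forms that holds outside a proper analytic set holds everywhere, \cite[Lemma~VIII.7.3]{D}.

For $f\in\PW^m$, let $\delta_f$ be interior multiplication by $f$ on $\Lambda E$, where $E=\C^m$ has the basis $e_1,\ldots,e_m$. We let the $e_l$ anti-commute with the $d\bar z_k$, so that $\nabla=\delta_f-\dbar$ is an anti-derivation with $\nabla^2=0$.

\begin{prop}\label{jac}
Let $f\in\PW^m$, $m\le n$, let $h\not\equiv0$ be an $m\times m$ minor of $(\partial f_j/\partial z_k)$, and put $Z^\circ=\{f=0,\ h\ne0\}$. There is an integer $k$, depending only on $n$, with the following properties.

\noindent (i) If $\phi\in\PW$ vanishes on $Z^\circ$, then $h^k\phi\in(f)\PW$.

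\noindent (ii) If $\phi\in\PW\otimes E$ and $\delta_f\phi=0$, then $h^k\phi\in\delta_f(\PW\otimes\Lambda^2E)$.

\noindent (iii) If $m=n$, then there are $g_\nu\in\PW$ and $q_\nu\in Q$ such that $q_\nu g_\nu\in(f)\PW$ and $g_\nu\to h^{2k}$ in $\PW$.
\end{prop}

For $m=0$ we put $h=1$, and then (i) and (ii) are trivial.

\begin{proof}
We may assume that $h$ is the Jacobian of $\Phi=(f,z'')$, where $z''=(z_{m+1},\ldots,z_n)$. Let $X=\{h\ne0\}$. A form on a subset of $X$ will be called {\it moderate} if it is bounded by $|h|^{-k}e^{Cp}$, with $k$ depending only on $n$. Since $h\in\PW$, we can always increase $k$.

Choose $C_0>0$ so that $\omega(z)=e^{C_0p(z)}$ bounds the operator norms of $\Phi'$ and $\Phi''$ in the ball $B(z,1)$. For $z\in X$ put $\lambda=|h(z)|/\omega^{n-1}\le\omega$. Then $\|\Phi'(z)^{-1}\|\le1/\lambda$, and $\|\Phi'-\Phi'(z)\|\le\lambda/2$ in $B(z,\lambda/2\omega)$. By the contraction principle, $\Phi$ has a holomorphic inverse $\Psi_z$ in the ball with center $\Phi(z)$ and radius
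$$
\epsilon(z)=\frac{\lambda^2}{4\omega}=\frac{|h(z)|^2}{4\omega(z)^{2n-1}}.
$$
It maps $\Phi(z)$ to $z$, takes values in $B(z,1/2)$, and satisfies $\|\Psi_z'\|\le2/\lambda$. If $z$ is close to $z_0$, then $\Psi_z=\Psi_{z_0}$ on their common domain.

Let $U=\{|f|<\epsilon\}\subset X$. For $z\in U$ the segment $(tf(z),z'')$, $0\le t\le1$, lies in the domain of $\Psi_z$. In particular, $\rho(z)=\Psi_z(0,z'')$ defines a holomorphic retraction $U\to Z^\circ$ with $|\rho(z)-z|\le1/2$.

Let $\phi$ be as in (i) or (ii), with values in $\Lambda^jE$ for $j=0$ or $j=1$, respectively. For $z\in U$ put
$$
\psi(z)=\int_0^1t^j\sum_{l=1}^m e_l\w\frac{\partial(\phi\circ\Psi_z)}{\partial\zeta_l}\big(tf(z),z''\big)\,dt.
$$
This is holomorphic and moderate in $U$. In the coordinates $\zeta=\Phi(z)$, the anti-commutator of $\delta_f$ and $\sum_1^m e_l\w\partial/\partial\zeta_l$ acts on $\Lambda^jE$-valued functions as $j+\sum_1^m\zeta_l\partial/\partial\zeta_l$. Since $\delta_f\phi=0$, we get
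$$
\delta_f\psi(z)=\int_0^1\frac{d}{dt}\Big(t^j\,\phi\circ\Psi_z\big(tf(z),z''\big)\Big)dt=\phi(z).
$$
For $j=0$ we have used that $\phi(\rho(z))=0$.

Let $\chi=\chi_0(|f|^2/\epsilon^2)$, where $\chi_0$ is smooth, equal to $1$ on $[0,1/4]$, and equal to $0$ on $[1/2,\infty)$. Then $\chi$ is smooth in $X$, its support in $X$ is contained in $U$, and $\dbar\chi$ is moderate. Put
$$
\sigma=\sum_{l=1}^m\frac{\bar f_l}{|f|^2}e_l,\qquad u=\sum_{l=1}^m\sigma\w(\dbar\sigma)^{l-1}.
$$
Then $\nabla u=1$ where $f\neq0$, and $u$ is moderate in the part of $X$ where $|f|\ge\epsilon/2$. The form
$$
\alpha=\phi-\nabla(\chi\psi)=(1-\chi)\phi+\dbar\chi\w\psi
$$
is $\nabla$-closed and moderate, and it is supported in that set. Hence $v=\chi\psi+u\w\alpha$ is moderate and $\nabla v=\phi$ in $X$.

For a suitable $k$ we thus have $|h^kv|\le e^{Cp}$, and the equation $\nabla(h^kv)=h^k\phi$ extends to $\C^n$. If $v_s$ is the component of $h^kv$ of bidegree $(0,s)$, this means that
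$$
\delta_fv_0=h^k\phi,\qquad \delta_fv_{s+1}=\dbar v_s.
$$
Put $\eta_{n+1}=0$. By \eqref{horm} we can solve $\dbar\eta_s=v_s+\delta_f\eta_{s+1}$ for $s=n,\ldots,1$ in $L^2$-spaces with weights $e^{-Cp}$, since each right hand side is $\dbar$-closed by the previous equation. Then $v_0+\delta_f\eta_1$ is holomorphic with coefficients in $\PW$, and $\delta_f$ maps it to $h^k\phi$. This proves (i) and (ii).

Now let $m=n$. The points of $Z^\circ$ are isolated points of the analytic set $\{f=0\}$, so each bounded set contains only finitely many of them. Moreover, $\rho$ is locally constant. Let $\chi_\nu$ be equal to $\chi$ where $|\rho|>\nu$, and to $0$ elsewhere in $X$. It is smooth in $X$ and vanishes for $|z|<\nu-1$. Since $|f|\ge\epsilon/2$ on the support of $\dbar\chi$, we may assume that
$$
|h^k\chi_\nu|+|h^k\dbar\chi_\nu|\,|f|^{-n}\le e^{Cp},
$$
uniformly in $\nu$. Take $\varphi=2n\log|f|+C'p$ with a large fixed $C'$, and solve $\dbar\eta_\nu=\dbar(h^k\chi_\nu)$ with the estimate \eqref{horm}. The right hand side of \eqref{horm} tends to $0$ by dominated convergence. Since $|f|\le e^{Cp}$, the entire functions $r_\nu=h^k\chi_\nu-\eta_\nu$ tend to $0$ in $\PW$.

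Near $a\in Z^\circ$ the function $\eta_\nu$ is holomorphic and $|f|^{-2n}$ is not integrable, so $\eta_\nu(a)=0$. Therefore $r_\nu(a)=h^k(a)$ if $|a|>\nu$. Let $q_\nu$ be the product of $z_1-a_1$ over all $a\in Z^\circ$ with $|a|\le\nu$. Then $q_\nu(h^k-r_\nu)$ vanishes on $Z^\circ$, and by (i) we can take $g_\nu=h^k(h^k-r_\nu)$.
\end{proof}

\section{Prime ideals of exponential polynomials}\label{prim}

In this section $n\ge1$. The letter $\Gamma$ always denotes a finitely generated subgroup of $\F^n$ that spans $\F^n$ over $\F$. If $\gamma_1,\ldots,\gamma_N$ is a basis of $\Gamma$ and $w_j=e^{i\gamma_j\cdot z}$, then $A_\Gamma=\C[z,w,w^{-1}]$ is a regular domain of dimension $n+N$. The ring $A$ is the directed union of the $A_\Gamma$.

Let $\p\subset A_\Gamma$ be a prime of height $m$. The fraction field $K$ of $A_\Gamma/\p$ has transcendence degree $d=n+N-m$ over $\C$. For a subgroup $\Sigma\subset\Gamma$, let $K_\Sigma\subset K$ be the subfield generated over $\C$ by all $\gamma\cdot z$ and $e^{i\gamma\cdot z}$ with $\gamma\in\Sigma$.

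We say that $\p$ is {\it thin} if it meets $Q$, or if $\trdeg K_\Sigma\le\rank\Sigma$ for some $\Sigma\ne0$. Every prime of $A_\Gamma$ that contains a thin prime is thin.

We say that $\p$ is {\it transversal} if there are $f_1,\ldots,f_m\in\p$ and an $m\times m$ minor $h$ of $(\partial f_j/\partial z_k)$ with $h\notin\p$. The derivatives are taken as functions in $\C^n$. Such $f_j$ are linearly independent in $K\otimes\p/\p^2$, so they generate the maximal ideal of the regular local ring $(A_\Gamma)_\p$. Hence there is $h_1\in A_\Gamma$ such that
\begin{equation}\label{trans}
h_1\p\subset(f)\subset\p,\qquad hh_1\notin\p.
\end{equation}

We recall Ax's theorem, \cite[Theorem~3]{Ax}. {\it Let $\D$ be a set of derivations of a field $K$ of characteristic zero, with field of constants $K^\D$. Let $x_j\in K$ and $y_j\in K^*$, $1\le j\le l$, satisfy $Dy_j=y_jDx_j$ for all $D\in\D$. If the $x_j$ are linearly independent over $\Q$ modulo $K^\D$, then}
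$$
\trdeg_{K^\D}K^\D(x,y)\ge l+\rank(Dx_j)_{D,j}.
$$

Returning to $\p$, let $\D$ be the space of all $v\in K^n$ such that $\sum v_k\partial f/\partial z_k=0$ in $K$ for every $f\in\p$. We identify $v$ with the derivation $\sum v_k\partial/\partial z_k$ of $K$. Put
$$
\Delta=\{\gamma\in\Gamma;\ \gamma\cdot v=0\text{ for all }v\in\D\}
$$
and
$$
s=\dim_K\D,\qquad N_0=\rank\Delta,\qquad d_0=\trdeg K_\Delta.
$$
Then $\Gamma/\Delta$ is torsion free and $K_\Delta\subset K^\D$. We also need the K\"ahler differentials
$$
\theta_\gamma=e^{-i\gamma\cdot z}\,d(e^{i\gamma\cdot z})-i\,d(\gamma\cdot z),
$$
which depend additively on $\gamma$.

\begin{lma}\label{count}
The $\theta_\gamma$ with $\gamma\in\Delta$ span $\Omega_{K_\Delta/\C}$; in particular $d_0\le N_0$. Moreover, $K^\D$ is algebraic over $K_\Delta$, and $s=n-m+N_0-d_0$.
\end{lma}

\begin{proof}
A $\C$-derivation of $K$ annihilates all $\theta_\gamma$ precisely when it acts on $A_\Gamma$ as $\sum v_k\partial/\partial z_k$, where $v_k$ is its value on $z_k$. These derivations form the space $\D$. Hence the $\theta_\gamma$, $\gamma\in\Gamma$, span a subspace of $\Omega_{K/\C}$ of dimension $d-s$. Let $t\le d_0$ be the dimension of the span of the $\theta_\gamma$, $\gamma\in\Delta$, in $\Omega_{K_\Delta/\C}$. Then
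$$
d-s\le t+N-N_0.
$$
Choose $\gamma_j\in\Gamma$ that give a basis of $\Gamma/\Delta$. By the definition of $\Delta$, the elements $i\gamma_j\cdot z$ are linearly independent over $\Q$ modulo $K^\D$. Since $\Gamma$ spans $\F^n$, the map $v\mapsto(\gamma_j\cdot v)_j$ is injective on $\D$. Ax's theorem therefore gives
$$
d-d_0\ge\trdeg_{K^\D}K\ge N-N_0+s\ge d-t\ge d-d_0.
$$
Equality holds throughout, and the lemma follows.
\end{proof}

The gradients of the elements of $\p$ span a subspace of $K^n$ of dimension $n-s=m-(N_0-d_0)$. Thus
\begin{equation}\label{nontrans}
\p\text{ is not transversal}\iff d_0<N_0.
\end{equation}
If $\Delta\ne0$, then $\p$ is thin by the lemma. If $\Delta=0$, then $K^\D=\C$, the prime $\p$ is transversal, and $n-m=s\ge1$. In this case Ax's theorem gives $\trdeg K_\Sigma>\rank\Sigma$ for all $\Sigma\neq0$, so $\p$ is thin only if it meets $Q$.

\begin{prop}\label{thin}
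Let $\p\subset A_\Gamma$ be thin.

\noindent (i) For each $a\in\C^n$ the ideal $\p\Ok_a$ meets $Q$.

\noindent (ii) There are $g\in A_\Gamma\setminus\p$, $g_\nu\in\PW$, and $q_\nu\in Q$ such that $g_\nu\to g$ in $\PW$ and $q_\nu g_\nu\in\p\PW$.
\end{prop}

\begin{proof}
If $\p$ meets $Q$, then (i) is clear and (ii) holds with $g=g_\nu=1$. We may therefore assume that $\Delta\ne0$.

Let $V$ be an irreducible component of the germ at $a$ of the zero set of $\p$. The restrictions to $V$ of $\gamma\cdot z$ and $e^{i\gamma\cdot z}$, $\gamma\in\Delta$, generate a field of transcendence degree at most $d_0\le N_0$. We apply Ax's theorem to the field of meromorphic functions on a coordinate ball in the regular part of $V$, with the coordinate derivations. It shows that $\gamma\cdot z$ is constant on $V$ for some nonzero $\gamma\in\Delta$. Thus a linear form vanishes on each component, and (i) follows from the local Nullstellensatz.

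For (ii), choose coordinates so that $\Delta$ spans $\F^l\times\{0\}$. Let $A_\Delta$ be the corresponding ring of exponential polynomials in $\C^l$, and let $\p_0=\p\cap A_\Delta$. Then $K_\Delta$ is the fraction field of $A_\Delta/\p_0$. By Lemma~\ref{count}, no nonzero $\C$-derivation of $K_\Delta$ annihilates all $\theta_\gamma$, $\gamma\in\Delta$. Hence the gradients of the elements of $\p_0$ span $K_\Delta^l$, so there are $f_1,\ldots,f_l\in\p_0$ whose Jacobian $h$ is not in $\p_0$. Now apply Proposition~\ref{jac}~(iii) in $\C^l$ and take $g=h^{2k}$.
\end{proof}

\begin{prop}\label{thick}
Suppose that $\p\subset A_\Gamma$ is not thin. Then $\p$ is transversal, its height is less than $n$, and the following holds.

\noindent (i) There is $g\in A_\Gamma\setminus\p$ such that $g\phi\in\p\PW$ for all $\phi\in\PW$ that belong to $Q^{-1}\p\Ok_a$ for every $a$.

\noindent (ii) For some $\Gamma'\supset\Gamma$, the ideal $\p A_{\Gamma'}$ is a finite intersection of primes $\p'$, of the same height as $\p$, such that each $\p'A$ is prime.
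\end{prop}

Part (ii) is essentially a lemma of Zilber; see \cite{BGH}.

\begin{proof}
We have $\Delta=0$, which gives the first assertions and also $K^\D=\C$.

(i) Let $b=(b_1,\ldots,b_t)$ be affine functions that form a basis for the image in $K$ of the space of all affine functions. Lift a basis of $\D$, after clearing denominators, to vector fields $D_1,\ldots,D_s$ with coefficients in $A_\Gamma$. They preserve $\p$, and hence each $\p\Ok_a$. Let $\vartheta$ run through all products of the $D_j$, including the empty one.

We claim that the vectors $\vartheta b$ span $K^t$. Otherwise there is a nonzero $c\in K^t$ with $c\cdot\vartheta b=0$ for all $\vartheta$. Choose it with as few nonzero entries as possible, one of them being $1$. Each $D_jc$ satisfies the same equations and has fewer nonzero entries, so $D_jc=0$. Thus $c\in\C^t$ and $c\cdot b=0$, a contradiction. It follows that some determinant $h_2=\det(\vartheta_ib_j)$ is not in $\p$.

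Take $f$, $h$, and $h_1$ as in \eqref{trans}, and let $a$ be a point where $f=0$ and $hh_1h_2\ne0$. Then $\p\Ok_a=(f)\Ok_a$ is the ideal of a smooth germ, so it is prime. Suppose that it contains a linear form $\ell$. Since $\ell\notin\p$, we have $\ell\equiv c\cdot b$ modulo $\p$ for some nonzero $c\in\C^t$. All $c\cdot\vartheta_ib$ then lie in $\p\Ok_a$ and so vanish at $a$, which contradicts $h_2(a)\ne0$.

Thus $\p\Ok_a$ does not meet $Q$, and the hypothesis on $\phi$ gives $\phi(a)=0$. This shows that $h_1h_2\phi$ vanishes on $Z^\circ$. By Proposition~\ref{jac}~(i) we can take $g=h^kh_1h_2$.

(ii) For $\Gamma'\supset\Gamma$ the algebra $A_{\Gamma'}$ is free and smooth over $A_\Gamma$. So $\p A_{\Gamma'}$ is radical, and its minimal primes have the same height as $\p$. They correspond to the minimal primes of $K\otimes_{\C[\Gamma]}\C[\Gamma']$, and their number does not decrease when $\Gamma'$ grows. We claim that it is bounded.

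Each $\Gamma'$ lies in a group $\nu^{-1}\Gamma\oplus\Gamma_1$, and the free summand $\Gamma_1$ only adds Laurent variables. By Kummer theory, the algebra
$$
K\otimes_{\C[\Gamma]}\C[\nu^{-1}\Gamma]=K[x_1,\ldots,x_N]/(x_j^\nu-w_j)
$$
is a product of fields, and their number is the order of the kernel of $\Gamma/\nu\Gamma\to K^*/(K^*)^\nu$. Since $\Delta=0$, the map $\gamma\mapsto e^{i\gamma\cdot z}$ embeds $\Gamma$ in $K^*/\C^*$. The latter group is free abelian, being a group of divisors on a normal projective model of $K$. Hence $\Gamma$ has finite index in its saturation $\tilde\Gamma$ in this group. The kernel in question is $(\Gamma\cap\nu\tilde\Gamma)/\nu\Gamma$, of order at most $[\tilde\Gamma:\Gamma]$. This proves the claim.

Choose $\Gamma'$ for which the number is maximal. Then each minimal prime of $\p A_{\Gamma'}$ remains prime in $A_{\Gamma''}$ for all $\Gamma''\supset\Gamma'$, and hence in $A$.
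\end{proof}

\section{Flatness and the local ideal}\label{flat}

We say that a $\PW$-module is {\it negligible} if each of its elements has a dense annihilator. If $J$ is a dense ideal and $gJ\subset J'$, then $g\in\overline{J'}$. It follows that a product of two dense ideals is dense, and that an extension of negligible modules is negligible. Submodules, quotients, and direct limits of negligible modules are negligible as well. For an $H$-module $M$ we put
$$
\kappa(M)=\ker\Big(M\otimes_H\PW\to\prod_{a\in\C^n}M\otimes_H\Ok_a\Big).
$$

\begin{thm}\label{core}
For every $H$-module $M$, the $\PW$-modules $\kappa(M)$ and $\Tor_i^H(M,\PW)$, $i\ge1$, are negligible.
\end{thm}

In the next two lemmas $S$ is either $\PW$ or one of the rings $\Ok_a$. For an $\Ok_a$-module, negligible will mean zero.

\begin{lma}\label{genflat}
If $M$ is a finitely generated $A_\Gamma$-module, then $\Tor_1^{A_\Gamma}(M,S)$ is annihilated by a finite product of thin primes.
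\end{lma}

\begin{proof}
By a prime filtration we may assume that $M=A_\Gamma/\p$. By Noetherian induction we may assume that the lemma holds for $M/gM$ whenever $g\notin\p$. If $\p$ is thin there is nothing to prove, so let $\p$ be transversal, with $f$, $h$, and $h_1$ as in \eqref{trans}.

The module $\Tor_1(A_\Gamma/(f),S)$ is a quotient of the Koszul homology $H_1(f;S)$, which is annihilated by a power of $h$. For $S=\PW$ this is Proposition~\ref{jac}~(ii). For $S=\Ok_a$ it holds because the Koszul homology sheaf is coherent and supported in $\{h=0\}$. Multiplication by $h_1$ on $M$ factors through $A_\Gamma/(f)$. Hence a power $g$ of $hh_1$ annihilates $\Tor_1(M,S)$. The exact sequence
$$
0\to M\stackrel{g}{\to}M\to M/gM\to0
$$
now shows that $\Tor_1(M,S)$ embeds in $\Tor_1(M/gM,S)$.
\end{proof}

If $\ell$ is a linear form, we may assume after a change of coordinates that $\ell=z_n$. Restriction to $\{z_n=0\}$ then gives isomorphisms
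\begin{equation}\label{restr}
\PW_n/\ell\PW_n\simeq\PW_{n-1},\qquad H_n/\ell H_n\simeq H_{n-1}.
\end{equation}
Indeed, let $\phi=f/(z_n^jq)\in H_n$, where $z_n$ does not divide $q$. On the hyperplane we have $\phi=(\partial^jf/\partial z_n^j)/(j!\,q)$, which belongs to $H_{n-1}$. Both restriction maps are surjective since one can extend independently of $z_n$. Their kernels are as stated since both rings are closed under entire division by $z_n$; for $\PW$ this follows from the maximum principle. A module that is negligible over $\PW_{n-1}$ is also negligible over $\PW_n$, since the inclusion $\PW_{n-1}\to\PW_n$ is continuous.

\begin{lma}\label{step}
Assume that in $n-1$ variables all $\Tor_i^H(\,\cdot\,,S)$, $i\ge1$, are negligible. Assume also that in $n$ variables every $Q^{-1}S$-module that is annihilated by a thin prime is negligible. Then $\Tor_i^H(M,S)$ is negligible for all $H_n$-modules $M$ and all $i\ge1$.
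\end{lma}

\begin{proof}
A linear form $\ell$ is a non-zerodivisor on $H$ and on $S$. So if $\ell M=0$, then
$$
\Tor_i^H(M,S)=\Tor_i^{H/\ell H}(M,S/\ell S).
$$
Here $S/\ell S$ is either zero or a ring of the same kind in $n-1$ variables, so this module is negligible by \eqref{restr}. By finite filtrations and direct limits, the conclusion follows for every $Q$-torsion module $M$.

Next let $M$ be a module over $R=Q^{-1}H=Q^{-1}A$. Then
$$
\Tor_1^H(M,S)=\Tor_1^R(M,Q^{-1}S)=\Tor_1^A(M,S)=\varinjlim_\Gamma\Tor_1^{A_\Gamma}(M,S).
$$
Each element comes from a finitely generated $A_\Gamma$-submodule of $M$, and so by Lemma~\ref{genflat} it is annihilated by a product of thin primes. The $Q^{-1}S$-module that it generates has a finite filtration whose quotients are annihilated by thin primes. Thus $\Tor_1^H(M,S)$ is negligible.

For an arbitrary $M$ there are exact sequences
$$
0\to T\to M\to M'\to0,\qquad 0\to M'\to Q^{-1}M\to T'\to0,
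$$
where $T$ and $T'$ are $Q$-torsion modules. We know that $\Tor_2(T',S)$, $\Tor_1(Q^{-1}M,S)$, and $\Tor_1(T,S)$ are negligible. Hence so are $\Tor_1(M',S)$ and $\Tor_1(M,S)$. The case $i>1$ follows by passing to syzygies.
\end{proof}

For $n=0$ all our rings are equal to $\C$. Lemma~\ref{step} and Proposition~\ref{thin}~(i) therefore give the following by induction.

\begin{cor}\label{locflat}
Each $\Ok_a$ is flat over $H$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{core}]
The case $n=0$ is trivial, so assume that the theorem holds in $n-1$ variables. By \eqref{restr} we then have that
\begin{equation}\label{hyp}
\kappa(M)\text{ is negligible if a linear form annihilates }M.
\end{equation}

{\it Step 1: thin primes.} Let $\p\subset A_\Gamma$ be thin, and put
$$
\bb=\{b\in H;\ qb\in\p H\text{ for some }q\in Q\},\qquad B=\bb\PW.
$$
We claim that $B$ is dense. The module $H/\bb$ embeds in $Q^{-1}(H/\p H)$. By Corollary~\ref{locflat}, $(H/\bb)\otimes\Ok_a$ embeds in $Q^{-1}(\Ok_a/\p\Ok_a)$, which is zero by Proposition~\ref{thin}~(i). For $M=H/(\bb+\ell H)$ we therefore have $\kappa(M)=\PW/(B+\ell\PW)$. By \eqref{hyp}, $B+\ell\PW$ is dense for each linear form $\ell$. Taking products, we find that
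\begin{equation}\label{dense}
B+q\PW\text{ is dense for each }q\in Q.
\end{equation}

Suppose that $B=B+\p\PW$ is not dense. Let $\q\supset\p$ be maximal among the ideals of $A_\Gamma$ for which $B+\q\PW$ is not dense. Since products of dense ideals are dense, $\q$ is prime, and it is thin because it contains $\p$. Apply Proposition~\ref{thin}~(ii) to $\q$. Then
$$
g_\nu(B+q_\nu\PW)\subset B+\q\PW.
$$
By \eqref{dense}, each $g_\nu$ is in the closure of $B+\q\PW$, and hence so is $g$. Since $g\notin\q$, this contradicts the maximality of $\q$, and the claim is proved.

Every $Q^{-1}\PW$-module that is annihilated by $\p$ is annihilated by $B$, and is thus negligible. Lemma~\ref{step} now gives the assertion about $\Tor$.

\smallskip
{\it Step 2: reduction to $R$-modules.} Call $M$ {\it good} if $\kappa(M)$ is negligible. Let $M'\subset M$. The kernel of $\kappa(M')\to\kappa(M)$ is a subquotient of $\Tor_1^H(M/M',\PW)$, so submodules of good modules are good. By Corollary~\ref{locflat}, an element of $M'\otimes\PW$ whose image lies in $\kappa(M)$ lies in $\kappa(M')$. Hence the sequence
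$$
\kappa(M')\to\kappa(M)\to\kappa(M/M')
$$
is exact, and extensions and directed unions of good modules are good. In view of \eqref{hyp}, all $Q$-torsion modules are good. Since $M$ modulo its $Q$-torsion embeds in $Q^{-1}M$, it remains to consider modules over $R=Q^{-1}A$.

\smallskip
{\it Step 3: induction over the height.} We show that for all $\Gamma$ and all primes $\p\subset A_\Gamma$, every $R$-module $M$ with $\p M=0$ is good. The case $\p=0$ then completes the proof.

If $\p$ is thin, then $M\otimes\PW$ itself is negligible by Step~1. This covers all primes of height at least $n$. Let $\p$ have height $m<n$, and assume the statement for all primes of greater height, in all the rings $A_{\Gamma'}$. An ideal contains a product of powers of its minimal primes, so the statement then holds for all ideals of height greater than $m$.

By Proposition~\ref{thick}~(ii) and a finite filtration of $M$, we may assume that $\p A$ is prime. We may still assume that $\p$ is not thin. By Step~2 we may also assume that $M=R/J$ is cyclic, where $J\supset\p R$.

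If $J\ne\p R$, then $J$ contains an element $b\in A_{\Gamma'}\setminus\p A_{\Gamma'}$ for some $\Gamma'\supset\Gamma$. The ideal $\p A_{\Gamma'}=\p A\cap A_{\Gamma'}$ is prime of height $m$. Thus $M$ is annihilated by the ideal $\p A_{\Gamma'}+(b)$, which has greater height or is the unit ideal, and so $M$ is good.

If $J=\p R$, then $M\otimes_HS=Q^{-1}(S/\p S)$ for $S=\PW$ and $S=\Ok_a$. By Proposition~\ref{thick}~(i), some $g\in A_\Gamma\setminus\p$ annihilates $\kappa(M)$. On the other hand, $g$ is injective on $M=Q^{-1}(A/\p A)$. The kernel of $g$ on $M\otimes\PW$ is therefore a quotient of $\Tor_1^H(M/gM,\PW)$, which is negligible. Hence $M$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ be the quotient of $H^r$ by the $H$-submodule spanned by the given generators. Then $\kappa(M)=I_\loc/I$, and the first assertion is contained in Theorem~\ref{core}. It implies that $I_\loc\subset\bar I$. By Krull's intersection theorem, membership in $I\Ok_a$ is defined by linear conditions on finite jets at $a$. Thus $I_\loc$ is closed, and $\bar I=I_\loc$.
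\end{proof}

\begin{proof}[Proof of Theorem~\ref{bs}]
The ideals $(f)^r$ and $(G)$ are generated by exponential polynomials. By \cite[Theorems~1.1 and 1.4]{A}, the stated size conditions imply that each germ of $\phi$ belongs to $(f)^r\Ok_a$ and $(G)\Ok_a$, respectively. Now apply Theorem~\ref{main}.
\end{proof}

\section{Systems of difference-differential equations}\label{dual}

Let $\E$ be $C^\infty(\R^n)$ if $\F=\R$, and $\Ok(\C^n)$ if $\F=\C$. The transform $\hat\mu(z)=\langle\mu,e^{ix\cdot z}\rangle$ identifies $\E'$ with $\PW$, and each $u\in\E$ defines a continuous functional on $\PW$; see \cite{E}. For $f\in\PW$, the convolution operator $f(D)$ is the transpose of multiplication by $f$.

\begin{proof}[Proof of Theorem~\ref{synth}]
Let $I$ be generated by the rows $(f_{j1},\ldots,f_{jr})$. Then $u\in\E^r$ is a solution if and only if it annihilates $I$. The function $P(x)e^{ia\cdot x}$ corresponds to the functional
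$$
\phi\mapsto\big(P(-i\partial/\partial z)\cdot\phi\big)(a),
$$
and every functional on finite jets at $a$ has this form. By Krull's theorem, a tuple $\phi\in\PW^r$ annihilates all solutions of this kind if and only if $\phi\in I_\loc$. By Theorem~\ref{main} it then belongs to $\bar I$, so it annihilates all solutions. The Hahn-Banach theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inhom}]
The closure of the range of $F(D)$ is the annihilator of $W=\{\phi\in\PW^s;\ \phi F=0\}$. Let $W_0$ be the $\PW$-module generated by $W\cap H^s$. Then
$$
W/W_0=\Tor_1^H(H^r/H^sF,\PW),
$$
which is negligible by Theorem~\ref{core}. Hence $W\subset\overline{W_0}$, so $W$ and $W_0$ have the same annihilator in $\E^s$.
\end{proof}

For Theorem~\ref{generic} we need a metric estimate. The map $f\mapsto f^c$ is an automorphism of $A_\Gamma$ that commutes with all $\partial/\partial z_k$.

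\begin{lma}\label{metric}
If the prime $\p\subset A_\Gamma$ is not transversal, then $\p^c\PW=\PW$ for almost every $c$.
\end{lma}

\begin{proof}
By \eqref{nontrans} we have $d_0<N_0$. Since $\Delta$ is a direct summand of $\Gamma$, we can replace $\p$ by $\p_0\subset A_\Delta$ as in the proof of Proposition~\ref{thin}. We may thus assume that $\p$ defines an algebraic variety $Y$ of dimension $d<N$, which we embed in $\C^{n+2N}$ by $(z,w,w^{-1})$. Put
$$
y(z,c)=\big(z,\ c_je^{i\gamma_j\cdot z},\ c_j^{-1}e^{-i\gamma_j\cdot z}\big),
$$
so that $f^c(z)$ is the value of $f$ at $y(z,c)$. We restrict $c$ to a compact subset of $(\C^*)^N$; then $|y(z,c)|\le e^{Cp(z)}$.

Let $L\geq 1$. For an integer $t\ge1$ put $\eta=e^{-Lt}$, and let $T_t$ be the set of $c$ such that $\dist(y(z,c),Y)<\eta$ for some $z$ with $p(z)\le t$. The constants $C$ in the next paragraph are independent of $L$ and $t$.

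The volume of $Y$ in a ball of radius $\varrho$ with center on $Y$ is comparable to $\varrho^{2d}$, by Lelong's inequality and the degree bound. Hence the relevant part of $Y$ is covered by at most $e^{Ct}\eta^{-2d}$ balls of radius $\eta$. Moreover, $c_j=w_je^{-i\gamma_j\cdot z}$ at the point $y(z,c)$. So if $p(z),p(z')\le t$ and $|y(z,c)-y(z',c')|\le4\eta$, then $|c-c'|\le e^{Ct}\eta$. The measure of $T_t$ is therefore at most
$$
e^{Ct}\eta^{2(N-d)}\le e^{(C-2L)t}.
$$
For large $L$ this is summable, so almost every $c$ lies in only finitely many $T_t$. For such a $c$ there is $C'$ with $\dist(y(z,c),Y)\ge e^{-C'p(z)}$ for all $z$.

Let $f$ be a tuple of polynomials that generates the ideal of $Y$. By \cite{H1} there are positive constants $C$, $k$, $k'$ such that
$$
\dist(y,Y)^k\le C(1+|y|)^{k'}|f(y)|.
$$
Thus $|f^c|\ge e^{-Cp}$ in $\C^n$ for some $C$. By \cite{H2}, a tuple in $\PW$ with such a lower bound generates the unit ideal.
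\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
For $S=\PW$ or $S=\Ok_a$, let $S^c$ be $S$ regarded as an $A_\Gamma$-algebra through $f\mapsto f^c$. Let $M$ be a finitely generated $A_\Gamma$-module. We say that $c$ is {\it admissible} for $M$ if $\Tor_1^{A_\Gamma}(M,S^c)=0$ for all these $S$, and
\begin{equation}\label{inj}
M\otimes\PW^c\to\prod_aM\otimes\Ok_a^c
\end{equation}
is injective. This property passes to extensions of modules.

We claim that almost every $c$ is admissible for $M$. As in Lemma~\ref{genflat}, we may assume that $M=A_\Gamma/\p$ and that the claim holds for $M/gM$ whenever $g\notin\p$. If $\p$ is not transversal, then all the modules involved vanish for almost every $c$, by Lemma~\ref{metric}.

If $\p$ is transversal, take $g=hh_1$ from \eqref{trans}. Since $h^c$ is a Jacobian minor of $f^c$, the proof of Lemma~\ref{genflat} shows that a power of $g$ annihilates $\Tor_1(M,S^c)$. If $\phi$ represents an element in the kernel of \eqref{inj}, then $h_1^c\phi$ vanishes on $\{f^c=0\}$. So by Proposition~\ref{jac}~(i), a power of $g$ annihilates this kernel too. Now let $c$ be admissible for $M/gM$. Then $g$ is surjective on $\Tor_1(M,S^c)$ and injective on $M\otimes\PW^c$. Hence $c$ is admissible for $M$, and the claim follows.

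Let $c$ be admissible for $M=A_\Gamma^r/A_\Gamma^sF$. The injectivity of \eqref{inj} means that $I=I_\loc$. Thus $I$, which is the range of the transpose of $F^c(D)$, is the annihilator of a set of exponential solutions, and so it is weak${}^*$ closed. By the closed range theorem for Fr\'echet spaces, $F^c(D)\E^r$ is closed. It is therefore equal to the annihilator of $\{\phi\in\PW^s;\ \phi F^c=0\}$. Since $\Tor_1(M,\PW^c)=0$, this module is generated by its elements in $A_\Gamma^s$.
\end{proof}

\def\listing#1#2#3{{\sc #1}:\ {\it #2},\ #3.}

\begin{thebibliography}{99}

\bibitem{A}\listing{M.\ Andersson}{Explicit versions of the Brian\c con-Skoda theorem with variations}{Michigan Math.\ J.\ {\bf 54} (2006), 361--373}

\bibitem{Ax}\listing{J.\ Ax}{On Schanuel's conjectures}{Ann.\ of Math.\ {\bf 93} (1971), 252--268}

\bibitem{BGH}\listing{M.\ Bays, M.\ Gavrilovich, M.\ Hils}{Some definability results in abstract Kummer theory}{Int.\ Math.\ Res.\ Not.\ (2014), 3975--4000}

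\bibitem{BD}\listing{C.\ A.\ Berenstein, M.\ A.\ Dostal}{The Ritt theorem in several variables}{Ark.\ Mat.\ {\bf 12} (1974), 267--280}

\bibitem{BGVY}\listing{C.\ A.\ Berenstein, R.\ Gay, A.\ Vidras, A.\ Yger}{Residue Currents and Bezout Identities}{Birkh\"auser, 1993}

\bibitem{BT}\listing{C.\ A.\ Berenstein, B.\ A.\ Taylor}{Interpolation problems in $\C^n$ with applications to harmonic analysis}{J.\ Analyse Math.\ {\bf 38} (1980), 188--254}

\bibitem{BTY}\listing{C.\ A.\ Berenstein, B.\ A.\ Taylor, A.\ Yger}{Sur les syst\`emes d'\'equations diff\'erence-diff\'erentielles}{Ann.\ Inst.\ Fourier {\bf 33} (1983), no.~1, 109--130}

\bibitem{BY1}\listing{C.\ A.\ Berenstein, A.\ Yger}{Ideals generated by exponential-polynomials}{Adv.\ Math.\ {\bf 60} (1986), 1--80}

\bibitem{BY2}\listing{C.\ A.\ Berenstein, A.\ Yger}{Exponential polynomials and $\D$-modules}{Compositio Math.\ {\bf 95} (1995), 131--181}

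\bibitem{BS}\listing{J.\ Brian\c con, H.\ Skoda}{Sur la cl\^oture int\'egrale d'un id\'eal de germes de fonctions holomorphes en un point de $\C^n$}{C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ A {\bf 278} (1974), 949--951}

\bibitem{D}\listing{J.-P.\ Demailly}{Complex Analytic and Differential Geometry}{online book, Grenoble, 2012}

\bibitem{E}\listing{L.\ Ehrenpreis}{Fourier Analysis in Several Complex Variables}{Wiley, 1970}

\bibitem{GL}\listing{H.\ Gl\"using-L\"uerssen}{A behavioral approach to delay-differential systems}{SIAM J.\ Control Optim.\ {\bf 35} (1997), 480--499}

\bibitem{G1}\listing{D.\ I.\ Gurevich}{Closed ideals with exponential-polynomial generators in rings of entire functions of two variables}{Izv.\ Akad.\ Nauk Armjan.\ SSR Ser.\ Mat.\ {\bf 9} (1974), 459--472}

\bibitem{G2}\listing{D.\ I.\ Gurevich}{Counterexamples to a problem of L.\ Schwartz}{Funct.\ Anal.\ Appl.\ {\bf 9} (1975), 116--120}

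\bibitem{H1}\listing{L.\ H\"ormander}{On the division of distributions by polynomials}{Ark.\ Mat.\ {\bf 3} (1958), 555--568}

\bibitem{H2}\listing{L.\ H\"ormander}{Generators for some rings of analytic functions}{Bull.\ Amer.\ Math.\ Soc.\ {\bf 73} (1967), 943--949}

\bibitem{H3}\listing{L.\ H\"ormander}{An Introduction to Complex Analysis in Several Variables}{3rd ed., North-Holland, 1990}

\bibitem{K}\listing{J.\ Kirby}{The theory of the exponential differential equations of semiabelian varieties}{Selecta Math.\ {\bf 15} (2009), 445--486}

\bibitem{MMRS}\listing{L.\ Ma, P.\ M.\ McDonald, Rebecca R.G., K.\ Schwede}{The Brian\c con-Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}{arXiv:2510.11540}

\bibitem{M}\listing{B.\ Malgrange}{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}{Ann.\ Inst.\ Fourier {\bf 6} (1956), 271--355}

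\bibitem{P}\listing{V.\ P.\ Palamodov}{Linear Differential Operators with Constant Coefficients}{Springer, 1970}

\bibitem{S}\listing{L.\ Schwartz}{Th\'eorie g\'en\'erale des fonctions moyenne-p\'eriodiques}{Ann.\ of Math.\ {\bf 48} (1947), 857--929}

\bibitem{Z}\listing{B.\ Zilber}{Pseudo-exponentiation on algebraically closed fields of characteristic zero}{Ann.\ Pure Appl.\ Logic {\bf 132} (2005), 67--95}

\end{thebibliography}

\end{document}
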